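# Laws of symmetric groups have superlinear length

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every nontrivial element of length $n$ in a free group lies outside some subgroup of index $O(n^{9/10}\log^4 n)$. Consequently, every law of $\mathrm{Sym}(m)$ has length at least $m^{10/9-o(1)}$. The best previous bound was $\frac52m-O(1)$, and superlinearity was an open problem. We also prove that every element of length $n$ that is not a proper power is primitive in a subgroup of index $O(n^{9/10}\log^4 n)$.

## 1. Introduction

Let $F$ be the free group on a finite set $X$ with $|X|\ge2$. For $1\neq w\in F$, let $D(w)$ be the least index of a subgroup of $F$ that does not contain $w$. The word $w$ is a *law* of a group $G$ if every homomorphism $F\to G$ kills it. By considering coset actions, one sees that $w$ is a law of $\mathrm{Sym}(m)$ if and only if $D(w)>m$. Let $\alpha(m)$ be the length of the shortest two-variable law of $\mathrm{Sym}(m)$.

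### Previous results

The bound $D(w)\le |w|+1$ is elementary. Buskin [5] proved $D(w)\le |w|/2+2$. In 2026, Beker, Milićević and Mrazović [2] improved this to
$$D(w)\le \tfrac25|w|+O(1)\quad\text{in rank two},\qquad\text{that is,}\qquad \alpha(m)\ge\tfrac52m-O(1).$$
They record that the superlinearity of $\alpha(m)$ is open. Bradford and Thom [4, Problem 4.3] had asked for new lower bounds on $\alpha(m)$, say of the form $\Omega(m\log m)$ or $\Omega(m^2)$. For the special class of identities between two positive words, a quadratic bound follows from work of Robson [11]. In the other direction, Kozma and Thom [9] proved $\alpha(m)\le\exp(O(\log^4m\log\log m))$.

Gupta and Kapovich [7] introduced the *primitivity index* $d_{\rm prim}(w)$. This is the least index of a subgroup of $F$ having a basis that contains $w$. It is the algebraic analogue of the degree needed to lift a closed curve on a surface to a simple one. They proved $d_{\rm prim}(w)\le|w|$ and asked for the true growth over words that are not proper powers. Powers are excluded because $d_{\rm prim}(a^n)=n$. To my knowledge, no sublinear upper bound was known.

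### New results

All constants below are absolute. In particular, they do not depend on the rank of $F$.

**Theorem A.** *If $1\ne w\in F$ has length at most $n$, where $n\geq 2$, then $D(w)\le Cn^{9/10}(\log n)^4$.*

**Corollary B.** *There is $c>0$ such that, for all $m\ge2$, every law of $\mathrm{Sym}(m)$ in any number of variables has length at least*
$$c\,\frac{m^{10/9}}{(\log m)^{40/9}}.$$

**Theorem C.** *If $1\neq w\in F$ is not a proper power and has length at most $n$, where $n\ge2$, then $d_{\rm prim}(w)\le Cn^{9/10}(\log n)^4$.*

Corollary B settles the superlinearity problem and exceeds the first bound proposed by Bradford and Thom by a power of $m$. It does not reach their second proposed bound, $\Omega(m^2)$.

The simplicity and non-filling indices of [7] are at most $d_{\rm prim}$, so Theorem C bounds them too. Gupta and Kapovich asked whether these two indices are sublinear even for random words.

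### Method

Our treatment of periodic stretches shares an observation with Gaster's proof [6] that the curve $ab^n$ has no simple lift to a cover of degree at most $n$. He observes that in a small labelled graph a long power must wind around a cycle, so the lift is again a spiral $ab^s$ in an embedded pair of pants.

Here winding serves as a construction rather than an obstruction. A spiral is not simple, but it occupies few vertices, and it crosses its $a$-edge only once however many times it winds. Edges crossed only once are exactly what Theorems A and C require. In Section 3 we wind any word covered by periodic stretches around a chain of short cycles.

The aperiodic part of a word needs a different argument, given in Section 4. We cut it into blocks and place them independently in a random cover of degree about $n/g^2$, so that each vertex is used about $g^2$ times. We then pass to a $\mathbb Z$-cover in which every block starts low, stays at a middle height, and ends high. This separates the ends of the blocks from almost everything else. Banaszczyk's vector balancing theorem lets us do this with about $g$ height levels rather than $g^2$, which saves a factor of about $g$.

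Section 5 shows that every word splits into pieces of these two kinds.

Several ingredients have precedents. Gluing graphs built for consecutive subwords is used in [2, 5]. Winding a power of a generator around a cycle whose length is a least non-divisor appears in [2, 8]. The idea of using a cover to keep a walk off a chosen edge comes from Borodin, Ruzzo and Tompa [3].

## 2. Preliminaries

### Parameters

Throughout, $n$ is larger than a suitable absolute constant, and
$$L=\lceil\log_2n\rceil,\quad g=\lfloor n^{1/10}/L\rfloor,\quad k=g^2L^4,\quad \ell=gk,\quad T=g\ell,\quad d=\lceil n/g^2\rceil .$$
These satisfy
$$T^2/d\le L^{-2},\qquad nL^3/g=O(n^{9/10}L^4).\tag{1}$$

### Folded graphs

Our graphs have directed edges labelled by $X$, with loops and multiple edges allowed. An edge labelled $x$ has a half-edge labelled $x$ at its origin and a half-edge labelled $x^{-1}$ at its terminus. Paths may cross edges in either direction, and they read words in $X^{\pm1}$. A graph is *folded* if the half-edges at each vertex have distinct labels.

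Write $P(t)$ for the vertex of a path $P$ at time $t$. *Step* $s$ goes from time $s-1$ to time $s$. A path is *embedded* if its vertices are all distinct.

The following lemma is standard [12].

**Lemma 2.1.** *Let $G$ be a connected folded graph with $m$ vertices.*

(a) *If a path in $G$ with distinct endpoints reads $w$, then $D(w)\le m$.*

(b) *If a loop at $z$ reads $w$ and is primitive in $\pi_1(G,z)$, then $d_{\rm prim}(w)\le m$.*

*Proof.* Each $x\in X$ defines a partial injection of the vertex set. Extending these to permutations embeds $G$ in a connected $m$-sheeted cover $\widehat G$ of the rose. In (a), $w$ is not in the stabilizer of the initial vertex. In (b), $\pi_1(G,z)$ is a free factor of the index-$m$ subgroup $\pi_1(\widehat G,z)$. ∎

### Layouts

A *layout* of a list $u_1,\dots,u_r$ of nonempty reduced words is a finite folded graph with paths $P_i$ reading $u_i$, in which each of the $2r$ endpoints is visited only once in total. Precisely,
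$$P_i(s)=P_j(t)\ \text{ and }\ s\in\{0,|u_i|\}\quad\Longrightarrow\quad(i,s)=(j,t).$$
We always delete unused vertices and edges, so each endpoint carries exactly one half-edge. Let $\kappa(u_1,\dots,u_r)$ be the least number of vertices in a layout. Taking disjoint unions shows that $\kappa$ is subadditive when lists are merged.

**Lemma 2.2.** *If $w=u_1\cdots u_r$ is reduced as written, then $\kappa(w)\le\kappa(u_1,\dots,u_r)$.*

*Proof.* Identify the end of $P_i$ with the start of $P_{i+1}$ for each $i<r$. The two half-edges at the identified vertex have different labels because $w$ is reduced. The result is a layout of $w$. ∎

### Periods

For a word $x_1x_2\cdots$, the *interval* $I=[a,b]$ consists of the steps $a+1,\dots,b$. It has length $|I|=b-a$ and carries the subword $x_{a+1}\cdots x_b$.

A word has *period* $p\ge1$ if $x_s=x_{s+p}$ whenever both letters are defined. The least period of a nonempty word $v$ is $\operatorname{per}(v)\le|v|$. It cannot increase on passing to a subword. We use three elementary facts.

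**(P1)** *Let $R$ be an embedded path of length $m$ in a folded graph, and let $v$ be a nonempty reduced word. At most $2m/\operatorname{per}(v)$ vertices are starting points of paths that read $v$ using only edges of $R$.*

Such a path runs monotonically along $R$. It is therefore an occurrence of $v$ in the word read by $R$, or in the inverse of that word. Distinct occurrences in one word start at least $\operatorname{per}(v)$ apart, and $|v|\ge\operatorname{per}(v)$.

**(P2)** *Let $z,z'$ be letters. If $yz$ has period $p$, $yz'$ has period $p'$, and $|y|\ge p+p'$, then $z=z'$.*

With $s=|y|+1$, we have $z=y_{s-p}=y_{s-p-p'}=y_{s-p'}=z'$.

**(P3)** *Suppose intervals $[a_i,b_i]$ cover all steps of a word and none is redundant. When ordered by left endpoint, they satisfy*
$$a_i<a_{i+1}\le b_i<b_{i+1},\qquad b_i<a_{i+2}.\tag{2}$$

The last inequality holds because otherwise the middle interval would be redundant. In particular, each step lies in at most two of the intervals, and the first and last steps each lie in only one.

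## 3. Winding periodic stretches

**Proposition 3.1.** *Let $v$ be a nonempty reduced word of length at most $n$, covered by intervals having periods $p_1,\dots,p_r\le k$.*

(a) *Suppose that every prefix or suffix of $v$ with a period at most $k$ has length at most $\ell$. Then $\kappa(v)=O(\ell+L\sum p_i)$.*

(b) *Suppose that $v$ is cyclically reduced, is not a proper power, and has $|v|>k$. Then $d_{\rm prim}(v)=O(L\sum p_i)$.*

*Proof of (a).* We may take each $p_i$ to be the least period of its interval. Extend each interval to a maximal interval with the same period, and discard redundant intervals one at a time. After renumbering, we have intervals $I_i=[a_i,b_i]$, $1\le i\le r$, satisfying (2). Regard them as segments of a geodesic $\gamma$ reading $v$ in the Cayley tree of $F$.

For $1<i<r$, let $Q_i$ be the least multiple of $p_i$ that is at least $p_{i-1}+p_i+p_{i+1}$. Then $\sum Q_i\le4\sum p_i$. Call $i$ *long* if $1<i<r$ and $|I_i|\ge2Q_i$, and *short* otherwise.

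For short $i$, put $A_i=I_i$. For long $i$, let $A_i$ be the bi-infinite line in the tree that extends $I_i$ with a $p_i$-periodic label. This label is reduced because $|I_i|>p_i$. In both cases $A_i\cap\gamma=I_i$, using maximality when $i$ is long. Put
$$J_i=A_i\cap A_{i+1}.$$
This is a connected subgraph containing $\gamma(a_{i+1})$ and $\gamma(b_i)$. It may be a single vertex.

*The overlaps are short.* We claim that
$$|J_i|<p_i+p_{i+1}.\tag{3}$$
If $i$ or $i+1$ is short, then $J_i=I_i\cap I_{i+1}$. If (3) failed, (P2) would show that $I_i$ extends one step to the right with period $p_i$, contrary to maximality. If both indices are long, then $A_i\ne A_{i+1}$, so the two lines diverge at some endpoint of $J_i$. Read both lines towards that endpoint. If (3) failed, (P2) would show that their next letters agree, a contradiction.

*Winding.* For short $i$, put $G_i=I_i$. By (2), the segments $J_{i-1}$ and $J_i$, when both are defined, are disjoint in $G_i$.

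For long $i$, parametrize $A_i$ by $\mathbb Z$, extending the parametrization of $I_i$. Put $N=\lfloor |I_i|/Q_i\rfloor\ge2$. By (3), any vertices $s\in J_{i-1}$ and $t\in J_i$ satisfy $|s-a_i|<Q_i$ and $|t-b_i|<Q_i$. Hence
$$(N-2)Q_i<t-s<(N+3)Q_i.$$
Let $\lambda_i$ be the least positive integer not dividing $(N-1)N(N+1)(N+2)$. Chebyshev's estimate $\log\operatorname{lcm}(1,\dots,\lambda)=\Omega(\lambda)$ gives $\lambda_i=O(L)$. None of the differences $t-s$ above is divisible by $\lambda_iQ_i$.

Let $G_i$ be the quotient of $A_i$ by translation through $\lambda_iQ_i$. This is a folded labelled cycle, because $p_i$ divides $Q_i$. The segments $J_{i-1}$ and $J_i$ embed in $G_i$ by (3), and their images are disjoint by the choice of $\lambda_i$.

*Gluing.* Form $G$ from the disjoint union of the $G_i$ by identifying, for each $i<r$, the copies of $J_i$ in $G_i$ and $G_{i+1}$.

Every vertex of $G$ either lies in a single $G_i$, or lies in some $J_i$ and belongs only to $G_i$ and $G_{i+1}$. In the second case, its labelled half-edges correspond bijectively to those of the same vertex in the subtree $A_i\cup A_{i+1}$. Hence $G$ is folded.

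The maps $I_i\to G_i$ agree on overlaps, so they define a path reading $v$. Its initial vertex lies in $G_1=I_1$ and in no other $G_i$, since $a_2>0$. That vertex is therefore visited only once. The same holds for the terminal vertex, so $G$ is a layout.

By hypothesis, $G_1$ and $G_r$ have at most $\ell+1$ vertices each. Every other $G_i$ has $O(LQ_i)$ vertices. This proves (a).

*Proof of (b).* Put $m=|v|$. We work in the bi-infinite word $\cdots vvv\cdots$, read along the axis $\gamma$ of $v$.

An interval with period $p\le k$ has length less than $m+p$, hence less than $2m$. Indeed, otherwise $x_s=x_{s+p}$ holds for $m$ consecutive values of $s$, and so for all $s$. The bi-infinite word then has period $\gcd(p,m)<m$, making $v$ a proper power.

Extend the given intervals maximally as before, and take all their translates by $m\mathbb Z$. Discard whole orbits for as long as the remaining intervals cover. If one orbit remains, (2) holds because its intervals have length less than $2m$. If several remain, each interval has length less than $m$ and shares no step with its own translates. Then no interval is redundant, so (2) holds again. Thus we obtain intervals $I_i$, $i\in\mathbb Z$, satisfying (2), with $I_{i+r}=I_i+m$ and $p_{i+r}=p_i$.

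Define $Q_i,A_i,J_i,G_i$ as in (a), now calling any $i\in\mathbb Z$ long if $|I_i|\ge2Q_i$. Glue $G_1,\dots,G_r$ to obtain a connected graph $G'$. It contains disjoint copies of $J_0$ and $J_r=vJ_0$. Identify these copies by translation by $v$. The resulting graph $G$ is folded by the same local check, and it has $O(L\sum p_i)$ vertices.

The segment $\gamma[a_1,a_{r+1}]$ gives a path in $G'$ from a vertex of $J_0$ to the corresponding vertex of $J_r$. Since $J_0$ is contractible, $\pi_1G=\pi_1G'*\mathbb Z$, where the second factor may be taken to be generated by the loop that this path becomes. That loop is thus primitive, and it reads a cyclic permutation of $v$. Apply Lemma 2.1(b). ∎

## 4. Laying out aperiodic blocks

A *block* is a reduced word $u$ of length at most $T$, together with two sets $S^-,S^+$ of $k$ steps each, satisfying the following conditions.

* $S^-$ lies among the first $\ell$ steps, $S^+$ lies among the last $\ell$ steps, and all of $S^-$ precedes all of $S^+$.
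* If an interval contains $j$ steps of $S^-$, or $j$ steps of $S^+$, then its least period is at least $j$.

A time $t\in\{0,\dots,|u|\}$ is *inner* if $\ell\le t\le|u|-\ell$, and *outer* otherwise. There are at most $2\ell$ outer times.

**Proposition 4.1.** *If $u_1,\dots,u_M$ are blocks and $M\le2n/T$, then $\kappa(u_1,\dots,u_M)=O(nL^3/g)$.*

We use the following theorem of Banaszczyk [1]. *If a convex body $K\subset\mathbb R^m$ has standard Gaussian measure at least $1/2$, and $v_1,\dots,v_N\in\mathbb R^m$ have Euclidean norm at most $1/5$, then some signed sum $\sum\pm v_i$ lies in $K$.*

The rounding argument of Lovász, Spencer and Vesztergombi [10] turns this into the form we need.

**Lemma 4.2.** *Let $A$ be a real $m\times N$ matrix whose columns have Euclidean norm at most $\rho$, where $\rho>0$. For every $y\in\mathbb R^N$ there is $z\in\mathbb Z^N$ with*
$$\|A(y-z)\|_\infty\le10\rho\sqrt{2\ln(4m)}.$$

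*Proof.* The centred cube of half-width $\sqrt{2\ln(4m)}$ has Gaussian measure at least $1/2$. So every set of columns has a signed sum of sup norm at most $\Delta=5\rho\sqrt{2\ln(4m)}$.

First replace $y$ by a vector in $2^{-h}\mathbb Z^N$, with $h$ so large that $Ay$ moves by at most $\Delta$. Then add $\pm2^{-h}$ to each coordinate not in $2^{1-h}\mathbb Z$, using the signs given above for those columns. The new vector lies in $2^{1-h}\mathbb Z^N$, and its image under $A$ has moved by at most $2^{-h}\Delta$. Repeating this reaches an integer vector with total error at most $2\Delta$. ∎

*Proof of Proposition 4.1.* It suffices to lay out at least half of the blocks on $O(nL^2/g)$ vertices. Repeating this on the remaining blocks uses them all in at most $L$ rounds. Note that
$$MT/d\le2g^2.\tag{4}$$

**Step 1: random placement.** Choose independent uniform permutations of $\{1,\dots,d\}$, one for each $x\in X$, and let $\Gamma$ be the resulting folded graph. Independently choose uniform vertices $z_1,\dots,z_M$. Let $P_i$ be the path from $z_i$ reading $u_i$. Given $\Gamma$, these paths are independent, and each $P_i(t)$ is uniformly distributed.

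We shall expose edges of $\Gamma$ one at a time. If at most $m$ edges have been exposed, then an unexposed half-edge leads to a vertex that is uniform on a set of at least $d-m$ vertices.

Let $\mathcal E_i$ be the event that $P_i$ is embedded. Expose $P_i$ alone. Until it first repeats a vertex, each step uses an unexposed edge, because $u_i$ is reduced. By (1),
$$\Pr(\mathcal E_i\text{ fails})\le \frac{T^2}{d-T}=O(L^{-2}).\tag{5}$$

A *cochain* is a real function on the edges of $\Gamma$. We evaluate it on a path by summing over the steps, with a minus sign when an edge is crossed backwards.

If $P_i$ is embedded, let $\eta_i$ be the cochain with value $1/k$ on each of the $2k$ steps of $P_i$ in $S_i^-\cup S_i^+$, in the direction of travel, and value zero on all other edges. Otherwise put $\eta_i=0$. For embedded $P_i$, the values $\eta_i(P_i[0,t])$ lie in $[0,2]$, and
$$\eta_i(P_i[0,t])=\begin{cases}0&\text{if }t=0,\\ 1&\text{if }t\text{ is inner},\\ 2&\text{if }t=|u_i|.\end{cases}\tag{6}$$

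**Step 2: different blocks interact weakly.** We claim that, for $i\ne j$ and every interval $I$ of $u_j$,
$$\mathbb E\big[\mathbf 1_{\mathcal E_j}\,\eta_i(P_j|_I)^2\big]\le\frac{48L|I|}{dk}.\tag{7}$$

Throughout this step, condition on an embedded value of $P_j$. This exposes at most $T$ edges. Put $R=P_j|_I$. Let $e_s$ be the edge crossed by step $s$ of $P_i$. For $s\le t$, let $p(s,t)$ be the least period of the subword of $u_i$ formed by steps $s,\dots,t$.

Let $S$ be either $S_i^-$ or $S_i^+$. By the definition of a block, every step $s$ satisfies
$$\sum_{t\in S,\ t\ge s}\frac1{p(s,t)}\le1+\frac12+\dots+\frac1k\le L.\tag{8}$$

Fix $s\le t$ in $S$, and consider the event that $P_i$ is embedded and $e_s,e_t\in R$. The vertex $P_i(s-1)$ is uniform and independent of $(\Gamma,z_j)$, so we may expose $P_i$ starting from that vertex. There are two cases.

*Case 1: all of $e_s,\dots,e_t$ lie in $P_j$.* These steps run monotonically along the arc $P_j$, so they all lie in $R$. By (P1), this has probability at most $2|I|/(d\,p(s,t))$.

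*Case 2: there is a largest $r$ with $s<r<t$ and $e_r\notin P_j$.* Fix $r$. The probability that $e_s\in R$ is at most $|I|/d$. Expose steps $s,\dots,r-1$, so that at most $2T$ edges are exposed in all.

On the event in question, $e_r$ is unexposed, because it is not in $P_j$ and $P_i$ is embedded. Moreover, steps $r+1,\dots,t$ lie in $P_j$. By (P1), step $r$ must therefore land in a set of at most $2T/p(r+1,t)$ vertices, and this set is determined by $P_j$. Since $d-2T\ge d/2$, the probability for this value of $r$ is at most
$$\frac{|I|}{d}\cdot\frac{4T}{d\,p(r+1,t)}.$$

Now sum over $t$ using (8), then over the at most $\ell$ values of $r$, and then over the $k$ values of $s$. Since $\ell T\le d$, we get
$$\sum_{\substack{s,t\in S\\ s\le t}}\Pr(\mathcal E_i,\ e_s\in R,\ e_t\in R)\le\frac{|I|}{d}\Big(2kL+\frac{4k\ell TL}{d}\Big)\le\frac{6kL|I|}{d}.$$

Let $N^\pm$ be the number of $s\in S_i^\pm$ with $e_s\in R$. The last bound gives $\mathbb E[\mathbf 1_{\mathcal E_i}(N^\pm)^2]\le12kL|I|/d$. Because $R$ crosses each edge at most once,
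$$|\eta_i(R)|\le\mathbf 1_{\mathcal E_i}(N^-+N^+)/k.$$
This proves (7).

**Step 3: one cochain for most blocks.** Put
$$\bar\eta_i=\mathbb E[\eta_i\mid\Gamma],\qquad \xi=\sum_i(\eta_i-\bar\eta_i),\qquad \nu_j=\sum_{i\ne j}(\eta_i-\bar\eta_i).$$
Then $\xi-\eta_j=\nu_j-\bar\eta_j$.

Given $\Gamma$, a fixed step of $P_j$ crosses a fixed edge with probability at most $1/d$. Hence $|\bar\eta_j|\le2/d$ on every edge, and
$$|\bar\eta_j(P_j[0,t])|\le2T/d\le1/20\quad\text{for all }t.$$

Given $(\Gamma,z_j)$, the summands of $\nu_j(P_j|_I)$ are independent and have mean zero. So (7) gives
$$\mathbb E\big[\mathbf 1_{\mathcal E_j}\,\nu_j(P_j|_I)^2\big]\le\frac{48ML|I|}{dk}.$$

We pass to a maximum over times by the usual Rademacher–Menshov argument. Call an interval of $u_j$ *dyadic* if it has the form $[s2^h,(s+1)2^h]$ with integers $s,h\ge0$. There are at most $2T$ dyadic intervals, and each step lies in at most $L$ of them. Every $[0,t]$ is a concatenation of at most $L$ of them. By Cauchy–Schwarz and (4),
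$$\mathbb E\Big[\mathbf 1_{\mathcal E_j}\max_t\nu_j(P_j[0,t])^2\Big]\le L\sum_{I\text{ dyadic}}\frac{48ML|I|}{dk}\le\frac{48L^3MT}{dk}\le\frac{96}{L}.$$

Combining this with (5) and Markov's inequality shows that, with probability $1-O(1/L)$,
$$P_j\text{ is embedded and }\ \big|\xi(P_j[0,t])-\eta_j(P_j[0,t])\big|\le\tfrac1{10}\ \text{ for all }t.\tag{9}$$

**Step 4: fixing the placement.** Let $Z_j$ count the triples $(s,i,t)$ in which $s\in\{0,|u_j|\}$, $i\ne j$, $t$ is an outer time of $u_i$, and $P_i(t)=P_j(s)$. By (4),
$$\mathbb EZ_j\le4M\ell/d\le8g.$$
Call $j$ *good* if (9) holds and $Z_j\le gL$. Each index is good with probability $1-O(1/L)$. By Markov's inequality, at least $3M/4$ indices are good with probability $1-O(1/L)$.

Given $\Gamma$, the number of paths visiting a fixed vertex is a sum of independent indicators with mean $\mu\le M(T+1)/d\le4g^2$. The probability that it is at least $m=24g^2$ is at most $\mu^m/m!\le(e\mu/m)^m\le2^{-m}$. Since $d\,2^{-24g^2}=o(1)$, a union bound covers all vertices.

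We may therefore fix an outcome in which at least $3M/4$ indices are good and every vertex lies on at most $24g^2$ of the paths.

**Step 5: rounding.** Form a matrix with one column for each edge of $\Gamma$, and one row for each pair $(j,I)$ with $j$ good and $I$ a dyadic interval of $u_j$. The entry is the signed number of times that $P_j|_I$ crosses the edge.

There are at most $2MT\le4n$ rows. Good paths are embedded, so all entries lie in $\{0,\pm1\}$, and each column has at most $24g^2L$ nonzero entries.

By Lemma 4.2, any real cochain can be replaced by an integer cochain with error $O(gL)$ on every row. The error on every initial segment of a good path is then at most $C_0gL^2$, for an absolute constant $C_0\geq1$.

Put $q=10\lceil C_0gL^2\rceil$ and round $q\xi$ in this way. By (9), the resulting integer cochain $\zeta$ satisfies
$$\big|\zeta(P_j[0,t])-q\,\eta_j(P_j[0,t])\big|\le q/5\qquad\text{for all good }j\text{ and all }t.\tag{10}$$

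**Step 6: lifting.** Let $\widetilde\Gamma$ have vertex set $\{1,\dots,d\}\times\mathbb Z$. For every edge $e$ of $\Gamma$ from $z$ to $z'$ and every $h\in\mathbb Z$, give it an edge from $(z,h)$ to $(z',h+\zeta(e))$ with the same label. This graph covers $\Gamma$, so it is folded. Call the second coordinate the *height*.

For each good $j$, choose $\theta_j$ independently and uniformly from $\{1,\dots,q/10\}$. Let $\widetilde P_j$ be the lift of $P_j$ starting at height $\theta_j$. Its height at time $t$ is $\theta_j+\zeta(P_j[0,t])$. By (6) and (10):

* all its heights lie in $[-0.3q,\,2.3q]$;
* it starts at height at most $0.3q$ and ends at height at least $1.7q$;
* at inner times its height lies in $[0.7q,\,1.3q]$.

Thus the lifts together use at most $3qd=O(nL^2/g)$ vertices, and no endpoint of a lift is visited by any lift at an inner time.

Call a good index $j$ *spoiled* if another lift visits an endpoint of $\widetilde P_j$. Such a visit must come from one of the triples $(s,i,t)$ counted by $Z_j$. For each triple, equality of heights prescribes the value of $\theta_j-\theta_i$, which has probability at most $10/q$. So $j$ is spoiled with probability at most $10gL/q=O(1/L)$.

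For some choice of the $\theta_j$, at most $M/4$ indices are spoiled. At least $M/2$ good indices remain. Their lifts are embedded and avoid one another's endpoints, so they form the required layout. ∎

## 5. Decomposing an arbitrary word

**Proposition 5.1.** *Let $w$ be a nonempty reduced word of length at most $n$. Suppose that every prefix or suffix of $w$ with a period at most $k$ has length at most $\ell$. Then $\kappa(w)=O(nL^3/g)$.*

*Proof.* **Marks.** Choose an inclusion-maximal set $U$ of steps of $w$ such that
$$|U\cap I|\le\operatorname{per}(I)\qquad\text{for every interval }I\text{ with }\operatorname{per}(I)\le k.$$
Call the elements of $U$ *marks*. The definition gives
$$|U\cap I|\ge j\ \text{ and }\ j\le k+1\quad\Longrightarrow\quad\operatorname{per}(I)\ge j.\tag{11}$$

Call $I$ *tight* if $|U\cap I|=\operatorname{per}(I)\le k$. A marked step is itself a tight interval. An unmarked step lies in a tight interval by maximality of $U$.

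Given any interval $V$, choose a minimal family of tight intervals covering it. Apply (P3) to their intersections with $V$. Each step of $V$ lies in at most two members of the family, and at most two members extend outside $V$. Each member contains at most $k$ marks. So the intersections cover $V$ by intervals with periods $p_i\le k$ satisfying
$$\sum p_i\le2|U\cap V|+2k.\tag{12}$$

**Cutting.** Divide $w$ into consecutive *cells* of length $\ell$, and group the cells into *sections* of $g$ consecutive cells. The last cell and the last section may be shorter. There are at most $2n/\ell$ cells and at most $2n/T$ sections. Call a cell *rich* if it contains at least $2k+2$ marks.

In each section with at least two rich cells, cut the first and last rich cells, each just after its $(k+1)$st mark. The subword between the two cuts has length at most $T$. Take $S^-$ to be its first $k$ marks and $S^+$ to be its last $k$ marks. By (11), it is a block. This gives a factorization
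$$w=v_0u_1v_1\cdots u_Mv_M,\qquad 0\le M\le2n/T,$$
where the $u_i$ are blocks and the $v_i$ are nonempty. Proposition 4.1 lays out all the blocks on $O(nL^3/g)$ vertices.

**The remaining pieces.** On each side of each cut there is an interval of length at most $\ell$ containing at least $k+1$ marks. By (11), its least period exceeds $k$. Together with the hypothesis on the ends of $w$, this shows that every $v_i$ satisfies the prefix and suffix condition of Proposition 3.1(a).

A mark in some $v_i$ lies either in a cell that is not rich, or in the first or last rich cell of a section. Hence
$$\sum_i|U\cap v_i|\le(2k+1)\frac{2n}{\ell}+2\ell\,\frac{2n}{T}=O(n/g).$$
By (12) and Proposition 3.1(a),
$$\sum_{i=0}^M\kappa(v_i)=O\big((M+1)(\ell+Lk)+Ln/g\big)=O(nL/g).$$
Take the disjoint union of all these layouts and apply Lemma 2.2. ∎

## 6. Proofs of the main results

Both $D$ and $d_{\rm prim}$ are invariant under conjugation, and both are at most $|w|+1$. We may therefore assume that $w$ is cyclically reduced and that $|w|$ is large.

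*Proof of Theorem A.* Write $w=x_1\cdots x_m$, and use the parameters of Section 2 with $n=2m$. Choose letters $a\notin\{x_1^{-1},x_m\}$ and $b\notin\{a,a^{-1}\}$ in $X^{\pm1}$. The conjugate
$$W=b\,a^k\,w\,a^{-k}\,b^{-1}$$
is reduced as written and has length at most $n$.

The words $ba^k$ and $a^{-k}b^{-1}$ have least period $k+1$, so $W$ satisfies the hypothesis of Proposition 5.1. By Lemma 2.1(a) and (1),
$$D(w)=D(W)\le\kappa(W)=O(n^{9/10}L^4).\qquad∎$$

*Proof of Corollary B.* If $w$ is a law of $\mathrm{Sym}(m)$ of length $N$, then
$$m<D(w)\le CN^{9/10}(\log N)^4.$$
If $N\ge m^2$, there is nothing to prove. Otherwise $\log N\le2\log m$, and rearranging gives the bound. ∎

*Proof of Theorem C.* Use the parameters of Section 2 with $n=|w|$.

Suppose first that some cyclic permutation $w'$ of $w$ has the property that its prefix and its suffix of length $\ell$ both have least period greater than $k$. Proposition 5.1 gives a layout of $w'$ on $O(nL^3/g)$ vertices. Identify its two endpoints. The graph stays folded because $w'$ is cyclically reduced.

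The resulting loop crosses its first edge exactly once, so that edge is nonseparating. Choose a spanning tree avoiding it. In the associated basis of the fundamental group, one generator occurs exactly once in the loop, so the loop is primitive. Lemma 2.1(b) and (1) give the bound.

Suppose now that there is no such cyclic permutation. Then, in the bi-infinite word $\cdots www\cdots$, at least one of $[t-\ell,t]$ and $[t,t+\ell]$ has a period at most $k$, for every integer $t$. So every step lies in an interval $[s,s+\ell+1]$ for which $[s,s+\ell]$ has a period at most $k$.

By (P3), a minimal family of these intervals covering $[0,n]$ has $O(n/\ell)$ members. Split each member into $[s,s+\ell]$ and a single step, and intersect the pieces with $[0,n]$. This covers $w$ by intervals whose periods are at most $k$ and sum to $O(nk/\ell)=O(n/g)$. Proposition 3.1(b) gives $d_{\rm prim}(w)=O(nL/g)$, which suffices by (1). ∎
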